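\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\O}{\mathcal{O}}
\renewcommand{\L}{\mathcal{L}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\w}{\mathfrak{w}}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\rr}{rr}
\DeclareMathOperator{\rk}{rk}

\begin{document}
\title[Forms in many variables over complete rings]{Forms in many variables over complete rings of any dimension}
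\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Hasse principle for orthogonal sums of forms of arbitrary degree, over fields finitely generated over a henselian Noetherian domain of any dimension. It follows that Brauer's theorem holds over the fraction field of $\Z_p[[T_1,\dots,T_n]]$, and of every complete Noetherian local domain with a $C_i$ residue field: a system of forms in sufficiently many variables has a nontrivial zero. The degrees may be divisible by the residue characteristic.
\end{abstract}

\maketitle

\section{Introduction}
This paper is about zeros of forms in many variables whose coefficients are power series in several indeterminates. A field is called a \emph{Brauer field} if any $r$ forms of degree at most $d$ have a nontrivial common zero as soon as the number of variables is large in terms of $r$ and $d$. Brauer \cite{Br} showed that it is enough to check this for single diagonal forms, and deduced that $p$-adic fields have the property. Over a discrete valuation ring, one sorts the coefficients of a diagonal form by their valuations, solves a congruence and applies Hensel's lemma. Over a ring of higher dimension, no single valuation controls the problem. Weierstrass preparation can remove one indeterminate, but it turns one equation into a system whose size depends on the coefficients. Two cases show where this leaves the subject.

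\medskip
The first is the fraction field of $k[[T_1,\dots,T_n]]$ with $k$ algebraically closed. Recall that a field is $C_i$ if every form of degree $d$ in more than $d^i$ variables has a nontrivial zero. For $n=1$ the field is $C_1$ (\cite{La1}, see also \cite{Gr}), and the question whether it is $C_n$ in general goes back to Lang. For $n=2$ the expected bound holds for diagonal forms \cite{CDLR}. Quadratic forms are treated over two-dimensional henselian rings in \cite{CTOP}, and for $n=3$ in \cite{Hu}.

\medskip
The second is the fraction field of $\Z_p[[T_1,\dots,T_n]]$. Here no $C_i$ property can hold, because none holds for $\Q_p$ \cite{AK}. Quadratic forms over $p$-adic function fields are well understood \cite{PS}, \cite{HHK}, \cite{Le}. The patching method of \cite{HHK}, and its analytic version \cite{Me}, apply to homogeneous varieties over curves. In degree at least three no group acts transitively, and \cite{Pu} obtains zeros of diagonal forms over the patches but not over the field itself. We know of no earlier bound for forms of degree at least three over $\Z_p[[T_1,\dots,T_n]]$ when $n\geq2$.

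\medskip
One is thus led to ask whether these fields are at least Brauer fields. We show that they are, in every dimension. The tool is a Hasse principle which becomes valid once sufficiently many locally isotropic forms are added together. Its statement uses the notation of \S\ref{not}.

\begin{theorem}\label{main}
Let $A$ be a Noetherian domain and $s\in A$ a nonzero element such that the pair $(A,sA)$ is henselian. Let $B\supset A[1/s]$ be a domain, finitely generated over $A$, whose fraction field $F$ satisfies $\delta(F)\leq N$. Let $d\geq2$ and
$$M=\binom{(d+1)N^2-1}{N^2-1}\leq(3d+3)^{N^2}.$$
Let $f_1,\dots,f_M$ be forms of degree $d$, nonsingular over $B$. If each $f_l$ is isotropic over every completion of $B$, then $f_1\perp\cdots\perp f_M$ is isotropic over $F$.
\end{theorem}

An induction on the dimension then answers the question above.

\begin{theorem}\label{brauer}
Let $A$ be a complete Noetherian local domain whose residue field is $C_i$ for some $i$, for instance finite or algebraically closed. Then every extension of $\Frac A$ of finite transcendence degree is a Brauer field.
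\end{theorem}

\subsection{Notation}\label{not}
Throughout, $A$ is a Noetherian ring.
\begin{itemize}
\item A form is \emph{isotropic} if it has a nontrivial zero. The sum of two forms in disjoint sets of variables is written $f\perp g$. A form with coefficients in a ring $B$ is \emph{nonsingular over $B$} if the ideal generated by its partial derivatives contains a power of each variable.
\item $u_d(L)$ is the supremum of the numbers of variables of anisotropic diagonal forms of degree $d$ over the field $L$.
\item Valuations are additive, and $v(w)=\min_jv(w_j)$ for a vector $w$. We write $\kappa_v$ for the residue field of $v$ and $\rr(v)$ for the rational rank of its value group. A valuation is \emph{real} if its value group lies in $\R$.
\item A \emph{field over $A$} is a field $L$ with a homomorphism $A\to L$. If $\p$ is its kernel, we put
$$\delta(L)=\dim A/\p+\trdeg(L/\kappa(\p)).$$
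If $v$ is a valuation of $L$ which is nonnegative on $A$, Abhyankar's inequality \cite{Ab}, applied to the local ring of $A/\p$ at the center of $v$, gives
\begin{equation}\label{abh}
\rr(v)+\delta(\kappa_v)\leq\delta(L).
\end{equation}
\item A \emph{completion} of an $A$-algebra $B$ is the completion of a residue field $\kappa(\p)$ of $B$ at a nontrivial real valuation which is nonnegative on $A$. If $B$ is a domain, then $\delta(\kappa(\p))\leq\delta(\Frac B)$, by \eqref{abh} for a valuation dominating $B_\p$.
\end{itemize}

\begin{remark}
Local-global principles for a single form already fail for quadratic forms in dimension two \cite{Ja}. Theorem \ref{main} makes no assumption on the residue fields, the characteristic or the singularities of $A$, and its proof does not use resolution of singularities.
\end{remark}

\begin{remark}
For diagonal forms whose degree $d$ is invertible in $A$, our bound is polynomial in $d$ (Theorem \ref{precise}). Brauer's passage from diagonal forms to general ones does not preserve polynomial bounds. So we do not answer Lang's question, nor do we prove that the fraction field of $k[[T_1,\dots,T_n]]$ is $C_i$ for some $i$.
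\end{remark}

\section{Proof of the main theorem}
We work on a compact space of valuations of the kind introduced by Berkovich \cite{Be}. The way we pass from an arbitrary cover of this space to a cover by $N$ sets is modelled on the shifted grids of dimension theory (cf. \cite{Os}). We first find $N$ approximate zeros of each $f_l$ which together work at all valuations. Next we read them on a projective model of $F$. Finally we combine them, using Serre's vanishing theorem, into a vector to which Hensel's lemma applies.

Choose generators $b_1,\dots,b_m$ of the $A$-algebra $B$, with $b_1=1/s$. Let $B_t$ be the $A$-module spanned by their monomials of degree at most $t$. Let $\V$ be the set of maps $\rho:B\to\R\cup\{+\infty\}$ such that $\rho(0)=+\infty$, $\rho(1)=0$ and
\begin{gather*}
\rho(gg')=\rho(g)+\rho(g'),\qquad\rho(g+g')\geq\min(\rho(g),\rho(g')),\\
\rho(A)\geq0,\qquad\min_i\rho(b_i)=-1.
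\end{gather*}
Since $\rho(B_t)\geq-t$, the set $\V$ is closed in a product of compact intervals $[-t,+\infty]$. It is therefore a compact Hausdorff space. Each $\rho\in\V$ defines a nontrivial real valuation on the residue field of the prime $\rho^{-1}(+\infty)$, hence a completion $E_\rho$ of $B$. By \eqref{abh}, the finite values of $\rho$ span a $\Q$-vector space of dimension at most $N$.

Let $n_l$ be the number of variables of $f_l$. For each $l$, fix identities
\begin{equation}\label{null}
X_i^a=\sum_j\Theta_{ij}(X)\,\partial_jf_l(X),\qquad1\leq i\leq n_l.
\end{equation}
Choose $c\geq1$ such that $B_c$ contains the coefficients of all the $f_l$ and all the $\Theta_{ij}$. Put $q=3c+1$.

We call a tuple $w=(w_1,\dots,w_M)$, with $w_l\in B^{n_l}$, an \emph{approximate zero at $\rho$} if
$$\rho(w_l)<+\infty\quad\text{and}\quad\rho(f_l(w_l))>d\,\rho(w_l)+q\qquad\text{for all }l.$$
This is an open condition on $\rho$. It is preserved when $w$ is multiplied by an element of finite value. By Taylor expansion, it also passes to any $w'$ such that
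\begin{equation}\label{close}
\rho(w'_l-w_l)>\rho(w_l)+q+c\qquad\text{for all }l.
\end{equation}
An approximate zero exists at every $\rho$. Indeed, we may approximate a nontrivial zero of $f_l$ over $E_\rho$ by a vector over the residue field of $\rho^{-1}(+\infty)$, clear denominators and lift to $B$.

\begin{lemma}\label{colors}
There are $N$ tuples $w^{(1)},\dots,w^{(N)}$ such that, for each $\rho\in\V$, one of them is an approximate zero at $\rho$.
\end{lemma}

\noindent\textbf{Proof:}
Cover $\V$ by finitely many open sets, on each of which a single tuple is an approximate zero.

\textbf{Step 1.} We refine this cover. By Lebesgue's covering lemma, there are integers $C,K\geq1$ and a nonempty finite set $\Sigma\subset B_C$ with the following property. If all the functions $\rho\mapsto\min(\rho(g),C)$, $g\in\Sigma$, vary by at most $1/K$ on a subset of $\V$, then this subset lies in a member of the cover.

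For $g\in\Sigma$, consider the finite family
$$g^{2K\nu}\,b_i^{\,1+\nu(2CK-\nu)},\qquad0\leq\nu\leq2CK,\quad1\leq i\leq m.$$
The least value of $\rho$ on this family is at most $-1$, as one sees from $\nu=0$. A member of least value has $\rho(b_i)=-1$. If $\rho(g)$ is finite, the value of a member with $\rho(b_i)=-1$ is
$$\big(\nu-K(C-\rho(g))\big)^2+\text{a term independent of }\nu.$$
If $\rho(g)=+\infty$, only $\nu=0$ gives a finite value. In both cases, since $\rho(g)\geq-C$, the index $\nu$ of a member of least value satisfies
\begin{equation}\label{pin}
\big|\nu-K\big(C-\min(\rho(g),C)\big)\big|\leq1/2.
\end{equation}

Let $\varphi_1,\dots,\varphi_R$ be the list of all products obtained by taking one member from the family of each $g\in\Sigma$. The function $\mu(\rho)=\min_r\rho(\varphi_r)$ is continuous, bounded and at most $-1$. Where $\rho(\varphi_r)=\mu(\rho)$, every factor of $\varphi_r$ has least value in its family. By \eqref{pin}, the set of such $\rho$ lies in an open set $\Omega_r$ on which some tuple $z^r$ is an approximate zero.

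\textbf{Step 2.} We perturb the minimum. On the compact set $\V\setminus\Omega_r$, the continuous function $\min(\rho(\varphi_r),0)-\mu(\rho)$ has a positive lower bound. Hence, for every $\theta\in\R^R$ close enough to $(1,\dots,1)$ and every $\rho\in\V$,
\begin{equation}\label{dom}
\text{if $r$ minimizes $\theta_r\rho(\varphi_r)$, then $\rho\in\Omega_r$ and $\rho(\varphi_r)<0$.}
\end{equation}
Choose $N$ such vectors $\theta^{(1)},\dots,\theta^{(N)}$ whose $NR$ coordinates are algebraically independent over $\Q$. Let $W_j$ be the open set of those $\rho$ for which exactly one index $r$ minimizes $\theta^{(j)}_r\rho(\varphi_r)$.

We claim that the $W_j$ cover $\V$. Suppose that $\rho$ lies in none of them. Then for each $j$ there are $r\neq r'$ with
$$\theta_r^{(j)}/\theta_{r'}^{(j)}=\rho(\varphi_{r'})/\rho(\varphi_r).$$
The $N$ numbers on the left are algebraically independent. But the quotients of elements of a $\Q$-subspace of $\R$ of dimension at most $N$ lie in a field of transcendence degree at most $N-1$. This contradiction proves the claim.

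\textbf{Step 3.} Choose compact sets $Y_j\subset W_j$ which still cover $\V$. Fix $j$, write $\theta=\theta^{(j)}$, and put
$$w^{(j)}=\sum_{r=1}^R\varphi_r^{\lceil T\theta_r\rceil}z^r$$
for a large real number $T$. The part $Y_{j,r}$ of $Y_j$ where $r$ is the minimizing index is compact, and it lies in $\Omega_r$ by \eqref{dom}. On $Y_{j,r}$, the values $\rho(z_l^r)$ are bounded above. The values $\rho(z_l^{r'})$ and $\rho(\varphi_{r'})$ are bounded below. For $r'\neq r$, the difference $\theta_{r'}\rho(\varphi_{r'})-\theta_r\rho(\varphi_r)$ has a positive lower bound. So for large $T$, inequality \eqref{close} holds on all of $Y_{j,r}$, with $w'=w^{(j)}$ and with $w$ the $r$-th term of the sum. Thus $w^{(j)}$ is an approximate zero at every point of $Y_j$.\quad$\Box$

\medskip
From now on $P=N^2$. If $x_h$ is a section of an invertible sheaf on a scheme $S$, we write $S_h$ for the open set where it does not vanish. We write $S_0$ for the zero locus of $s$.

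\begin{lemma}\label{model}
There are an integral projective $A$-scheme $S$ with function field $F$, an invertible ideal $\G\subset\O_S$, and nonzero sections $x_1,\dots,x_P$ of an ample invertible sheaf $\L$, without common zero, with the following property. For each $h\leq P$ and $l\leq M$, there are $w,u\in F^{n_l}$ such that
\begin{equation}\label{line}
f_l(w+Tu)=\gamma_0+T+\gamma_2T^2+\cdots+\gamma_dT^d,
\end{equation}
with $\gamma_0\in s\,\G(S_h)$ and $\gamma_j\in\G^{1-j}(S_h)$ for $j\geq2$.
\end{lemma}

\noindent\textbf{Proof:}
A tuple with a zero component $w_l$ is nowhere an approximate zero, so we may assume that all the vectors $w_l^{(j)}$ are nonzero. Consider the fractional ideals
$$\J=(1,b_1,\dots,b_m),\qquad\w_{j,l}=(\text{coordinates of }w_l^{(j)}),\qquad\J^qf_l(w_l^{(j)})+\w_{j,l}^d.$$
Each is generated by finitely many elements of $F$, which define an $F$-point of a projective space over $A$. Let $S$ be the closure of the resulting point in the product of these spaces. All these ideals are invertible on $S$. We have $\dim S\leq N$, so $\dim S_0\leq N-1$. Moreover $B_t\subset\J^t(S)$ and $\J^{-1}\subset s\O_S$. Put $\G=\J^{-3c}$.

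Let $U_j\subset S$ be the dense open set where $\J^qf_l(w_l^{(j)})\subset\w_{j,l}^d$ for all $l$. We show that the $U_j$ cover $S_0$. Given $y\in S_0$, take a discrete valuation $v$ of $F$ dominating $\O_{S,y}$. Since $v(s)>0$, we can scale it so that $v(\J)=-1$. Its restriction to $B$ then belongs to $\V$. By Lemma \ref{colors} there is a $j$ such that
$$v\big(\J^qf_l(w_l^{(j)})\big)>v(\w_{j,l}^d)\qquad\text{for all }l.$$
Over a local domain, a sum of two principal fractional ideals which is principal equals one of them. Here it must be $\w_{j,l}^d$, so $y\in U_j$.

Fix an ample invertible sheaf on $S$ and an index $j$. Any finite subset of $U_j$ has an open neighborhood in $U_j$ on which all the $\w_{j,l}$ are trivial. By prime avoidance, a positive power of the ample sheaf has a nonzero section whose nonvanishing locus contains this finite subset and lies in this neighborhood. Apply this to the generic points of $S_0\cap U_j$, then to the generic points of the part where the section just chosen vanishes, and so on. The dimension drops each time, so we obtain $N$ sections without common zero on $S_0\cap U_j$.

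Doing this for each $j$ gives $P$ sections $x_h$ without common zero on $S_0$. They have none on $S$, because $S$ is proper over $A$ and $s$ lies in the Jacobson radical of $A$. After replacing them by powers, they are sections of one ample sheaf $\L$.

Each $S_h$ is affine and lies in some $U_j$, with $\w_{j,l}$ trivial on $S_h$. Let $w$ be the quotient of $w_l^{(j)}$ by a generator of $\w_{j,l}$ on $S_h$. The coordinates of $w$ generate the unit ideal of $\O(S_h)$, and
$$f_l(w)\in\J^{-q}(S_h)\subset s\,\G(S_h).$$
The $a$-th powers of these coordinates also generate the unit ideal. So \eqref{null} gives a vector $u$ with coordinates in $\J^c(S_h)$ such that $\sum_iu_i\,\partial_if_l(w)=1$. This is \eqref{line}, with $\gamma_j\in\J^{(j+1)c}(S_h)$. For $j\geq2$ we have $(j+1)c\leq3c(j-1)$, so $\gamma_j\in\G^{1-j}(S_h)$.\quad$\Box$

\medskip
\noindent\textbf{Conclusion:}
Replace $\L$ and the $x_h$ by a common high power. We may then assume that, for all the data \eqref{line} attached to $S_h$,
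\begin{equation}\label{ext}
x_h\gamma_0\in s\,H^0(S,\G\otimes\L),\qquad x_h\gamma_j\in H^0(S,\G^{1-j}\otimes\L)\quad(j\geq2).
\end{equation}
By Serre's vanishing theorem we may also assume that $H^i(S,\G\otimes\L^t)=0$ for all $i,t\geq1$. Put $G_t=H^0(S,\G\otimes\L^t)$; these are finite $A$-modules. The Koszul complex of $x_1,\dots,x_P$ is exact. Twisting it by $\G\otimes\L^t$ and using the vanishing gives
\begin{equation}\label{kos}
G_t=x_1G_{t-1}+\cdots+x_PG_{t-1}\qquad\text{for }t>P.
\end{equation}
We trivialize $\L$ at the generic point, so that all sections become elements of $F$.

Put $e=dP$. There are exactly $M$ multi-indices $\alpha\in\N^P$ with $|\alpha|=e$, and we use them to label the forms. For each $\alpha$ choose $h=h(\alpha)$ with $\alpha_h\geq1$. Let $w_\alpha$, $u_\alpha$, $\gamma_{\alpha,j}$ be the data \eqref{line} for $f_\alpha$ on $S_h$. We look for a zero of the form
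$$y_\alpha=x^\alpha w_\alpha+x_h\xi_\alpha u_\alpha,\qquad\xi_\alpha\in G_{e-1}.$$
By homogeneity,
\begin{equation}\label{dev}
f_\alpha(y_\alpha)=\gamma_{\alpha,0}\,x^{d\alpha}+x^{(d-1)\alpha}x_h\xi_\alpha+\sum_{j=2}^d\gamma_{\alpha,j}\,x^{(d-j)\alpha}x_h^j\,\xi_\alpha^j.
\end{equation}
By \eqref{ext}, the first term lies in $sG_{de}$, and the term of degree $j$ comes from a multilinear map $(G_{e-1})^j\to G_{de}$.

We claim that the linear part
$$\ell:\bigoplus_\alpha G_{e-1}\longrightarrow G_{de},\qquad(\xi_\alpha)\longmapsto\sum_\alpha x^{(d-1)\alpha}x_{h(\alpha)}\xi_\alpha,$$
is surjective. By \eqref{kos}, $G_{de}$ is the sum of the modules $x^\beta G_P$ with $|\beta|=de-P$. For such a $\beta$, put $\nu_h=\max(0,\lceil\beta_h/(d-1)\rceil-1)$. Then
$$\sum_h\nu_h\geq\frac{de-P}{d-1}-P=e,$$
so there is an $\alpha\leq\nu$ with $|\alpha|=e$. Whenever $\alpha_h\geq1$ we have $(d-1)\alpha_h<\beta_h$. Hence $x^{(d-1)\alpha}x_{h(\alpha)}$ divides the monomial $x^\beta$, and the claim follows.

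Choose generators $g_1,\dots,g_n$ of $G_{de}$ and elements $\xi^{(i)}$ with $\ell(\xi^{(i)})=g_i$. Substituting $\xi=\sum_it_i\xi^{(i)}$ in \eqref{dev}, we get
$$\sum_\alpha f_\alpha(y_\alpha)=\sum_{i=1}^n\big(sa_i+t_i+Q_i(t)\big)\,g_i,$$
where $a_i\in A$ and the polynomials $Q_i\in A[t_1,\dots,t_n]$ have no term of degree less than $2$. Since $(A,sA)$ is henselian, the equations $sa_i+t_i+Q_i(t)=0$ have a solution with all $t_i\in sA$. This gives a zero of $f_1\perp\cdots\perp f_M$ with all $\xi_\alpha\in sG_{e-1}$.

It remains to see that this zero is not trivial. The set $S_0$ is nonempty, so it meets some $S_h$. Take $\alpha$ with $x^\alpha=x_h^e$. Then $y_\alpha=x_h^e(w_\alpha+\tau u_\alpha)$ with $\tau=\xi_\alpha/x_h^{e-1}\in s\,\G(S_h)$. The derivative of \eqref{line} at $T=\tau$ lies in $1+s\,\O(S_h)$, so it is not zero. The gradient of $f_\alpha$ vanishes at the origin, because $d\geq2$. Hence $y_\alpha\neq0$.\quad$\Box$

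\section{Application to Brauer's theorem}
Theorem \ref{brauer} is a special case of the following statement, in which $A$ need not be local.

\begin{theorem}\label{precise}
Let $k$ be a $C_i$ field. Let $A$ be a Noetherian ring, complete with respect to an ideal $I$ such that $A/I$ is a finitely generated $k$-algebra. Let $F$ be a field over $A$ with $\delta(F)\leq N$. Then $u_d(F)$ is bounded in terms of $d$, $i$ and $N$ only. If $d$ is invertible in $k$, then
\begin{equation}\label{bound}
u_d(F)<(d^i+1)\,d^N(3d+3)^{N^3}.
\end{equation}
In particular $F$ is a Brauer field.
\end{theorem}

\begin{example}
For $A=\Z_p[[T_1,\dots,T_n]]$ and $F=\Frac A$ we take $i=1$ and $N=n+1$. The diagonal form whose coefficients are the monomials $p^{a_0}T_1^{a_1}\cdots T_n^{a_n}$, $0\leq a_j<d$, is anisotropic. So for $p\nmid d$ we have
$$d^{n+1}\leq u_d(F)<(d+1)\,d^{n+1}(3d+3)^{(n+1)^3}.$$
Taking for $A$ the $p$-adic completion of $\Z[T_1,\dots,T_n]$ and using Noether normalization, we see that the fraction field of every affinoid domain over a $p$-adic field is a Brauer field.

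The proof of \eqref{bound} uses only one property of $k$, namely that $u_d(L)\leq d^{i+j}$ for every extension $L/k$ of transcendence degree $j$. This holds with $i=0$ when $k$ is real closed and $d$ is odd \cite{La2}. By Birch's reduction to diagonal forms \cite{Bi}, any system of forms of odd degrees in sufficiently many variables over $\R[[T_1,\dots,T_n]]$ therefore has a nontrivial zero.
\end{example}

\noindent\textbf{Proof:}
The last assertion follows from the first by Brauer's theorem \cite{Br}: a field with $u_d<+\infty$ for all $d$ is a Brauer field. Since $u_1=1$, let $d\geq2$. Let $\mathcal{C}_N$ be the class of all fields $L$ over $A$ with $\delta(L)\leq N$. We use two classical facts.

(a) A system of $t$ diagonal forms of degree $d$ over a field $L$, in at least $(u_d(L)+1)^t$ variables, has a nontrivial zero. Indeed, solve the first equation on disjoint groups of $u_d(L)+1$ variables. The other forms are diagonal on the span of these solutions, and we conclude by induction on $t$.

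(b) If $E$ is complete for a real valuation $v$ and $d$ is invertible in $\kappa_v$, then $u_d(E)\leq d^{\rr(v)}u_d(\kappa_v)$. Indeed, the value group has at most $d^{\rr(v)}$ classes modulo $d$, and Hensel's lemma applies to the coefficients lying in one class.

Let $F\in\mathcal{C}_N$. If $I$ maps to zero in $F$, then $F$ has transcendence degree at most $N$ over $k$. In that case $u_d(F)\leq d^{i+N}$ by the Lang--Nagata theorem \cite{La1}, \cite{Na}. This covers $N=0$, because $I$ lies in every maximal ideal of $A$.

Suppose instead that some $s\in I$ is nonzero in $F$, and that $d$ is invertible in $F$. The image $A'$ of $A$ in $F$ is $s$-adically complete. A diagonal form with nonzero coefficients $a_j\in F$ is nonsingular over $B=A'[1/s,1/d,a_j^{\pm1}]$. Splitting its variables into $M$ groups and applying Theorem \ref{main}, we obtain
\begin{equation}\label{rec}
u_d(F)+1\leq(3d+3)^{N^2}\,\sup_E\,\big(u_d(E)+1\big).
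\end{equation}
Here $E$ runs over the completions of fields $L\in\mathcal{C}_N$ in which $d$ is invertible, at nontrivial real valuations $v$ which are nonnegative on $A$. By \eqref{abh} we have $\kappa_v\in\mathcal{C}_{N-\rr(v)}$, and $\rr(v)\geq1$.

\medskip
i) Suppose that $d$ is invertible in $k$, hence in $A$. Let $\beta_N$ be the right side of \eqref{bound}. By (b) and induction on $N$,
$$u_d(E)+1\leq d^{\rr(v)}\beta_{N-\rr(v)}\leq d\,\beta_{N-1}.$$
Since $N^2+(N-1)^3\leq N^3$, inequality \eqref{rec} gives \eqref{bound}.

\medskip
ii) Suppose that $k$ has characteristic $p$ dividing $d$. Write $d=Qm$ with $Q=p^a$ and $p\nmid m$. We first note that
\begin{equation}\label{pdeg}
[L:L^p]\leq p^{\,i+\delta(L)}\qquad\text{for every field $L$ over $A$ of characteristic $p$.}
\end{equation}
Indeed $[k:k^p]\leq p^i$, because elements linearly independent over $k^p$ are the coefficients of an anisotropic diagonal form of degree $p$. The image $D$ of $A$ in $L$ has finite Frobenius, because $D/ID$ does and $D$ is $I$-adically complete. For a maximal ideal $\mathfrak{n}$ of $D$, Kunz's formula \cite{Ku} gives
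$$[\Frac D:(\Frac D)^p]=[\kappa(\mathfrak{n}):\kappa(\mathfrak{n})^p]\;p^{\dim D_{\mathfrak{n}}},$$
and $\kappa(\mathfrak{n})$ is finite over $k$. Finally, adjoining a transcendental element multiplies this degree by $p$, and an algebraic extension does not increase it.

$\bullet$ If $F$ has characteristic $p$, write the coefficients of a diagonal form in a basis $(\epsilon_\lambda)$ of $F$ over $F^Q$, say $a_j=\sum_\lambda\epsilon_\lambda a_{j\lambda}^Q$. Then
$$\sum_ja_jX_j^d=\sum_\lambda\epsilon_\lambda\Big(\sum_ja_{j\lambda}X_j^m\Big)^Q.$$
By \eqref{pdeg} it suffices to solve at most $Q^{i+N}$ diagonal equations of degree $m$. This is done by (a) and i).

$\bullet$ If $F$ has characteristic zero, we use \eqref{rec} and induction on $N$. The fields $E$ in \eqref{rec} have characteristic zero, since every prime other than $p$ is invertible in $A$. If $\kappa_v$ has characteristic zero, then (b) and the induction hypothesis bound $u_d(E)$. It remains to bound $u_d(E)$ when $\kappa_v$ has characteristic $p$. The valuation need not be discrete, nor its residue field perfect. We normalize it by $v(p)=1$, write $\O$ for the valuation ring of $E$, and put $t=4Q^{i+N}$.

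\begin{lemma}\label{frob}
If $n>t$ and $a_1,\dots,a_n\in\O$, there is a $y\in\O^n$ with $v(y)=0$ and $v(\sum_ja_jy_j^Q)\geq1/2$.
\end{lemma}

\noindent\textbf{Proof of the lemma:}
Recall that $E$ is the completion of a field $L\in\mathcal{C}_N$. Replace $A$ by its image in $L$. Let $\q$ be the center of $v$ on $A$, and put $\kappa_0=\kappa(\q)$. The map $A_\q\to\O$ extends by continuity to the completion of $A_\q$, and its image is a complete local domain of characteristic zero. By Cohen's structure theorem, this image is finite over a subring $W[[T_1,\dots,T_h]]$. Here $h\leq\dim A_\q-1$, and $W$ is a complete discrete valuation ring with uniformizer $p$ and residue field $\kappa_0$.

Put $E_0=W[1/p]$. Let $L_0\subset E$ be generated over $E_0$ by the $T_j$ and a transcendence basis of $L$ over $\Frac A$. Every element of $L$ is a simple root of a polynomial with coefficients in the closure of $L_0$. Moving these coefficients into $L_0$ and applying Hensel's lemma, we see that the elements of $E$ algebraic over $L_0$ are dense. Only the classes of the $a_j$ modulo $p$ matter, so we may assume that they are algebraic over $L_0$. The dimension $g$ of $E_0[a_1,\dots,a_n]$ is then at most $N-1-\dim A/\q$. By \eqref{pdeg},
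\begin{equation}\label{count}
[\kappa_0:\kappa_0^Q]\;Q^{g+1}\leq Q^{i+N}.
\end{equation}

We now count dimensions, as in the proof of Tsen's theorem. Let $H_z$ be the $E_0$-span of the monomials of degree at most $z$ in the $a_j$. For large $z$ its dimension is a polynomial of degree $g$ in $z$. So we can fix $z$ with
$$\dim H_{Qz+1}\leq2Q^g\dim H_z.$$
Since $E_0$ is complete and discretely valued, every finite-dimensional $E_0$-subspace of $E$ has a basis $(\epsilon_\nu)$ such that $0\leq v(\epsilon_\nu)<1$ and
$$v\Big(\sum_\nu\lambda_\nu\epsilon_\nu\Big)=\min_\nu v(\lambda_\nu\epsilon_\nu)\qquad(\lambda_\nu\in E_0).$$
Take such a basis of $H_z$. At least a fraction $1/(2Q)$ of its members have their values in the same half-open interval of length $1/(2Q)$. Let $\epsilon$ be one of least value among these members, and let $\Lambda$ be the $W$-module spanned by their quotients by $\epsilon$. The elements of $\Lambda\setminus p\Lambda$ have values in $[0,1/(2Q))$. The $W$-module $\Lambda'=\O\cap\epsilon^{-Q}H_{Qz+1}$ is free, and
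$$\rk\Lambda'\leq4Q^{g+1}\rk\Lambda.$$

The product of $a_j$ with any $Q$ elements of $\Lambda$ lies in $\Lambda'$. Hence $y\mapsto\sum_ja_jy_j^Q$ induces an additive map $(\Lambda/p\Lambda)^n\to\Lambda'/p\Lambda'$. This map is $\kappa_0$-linear if $\lambda\in\kappa_0$ acts on the target by $\lambda^Q$. For that structure, \eqref{count} shows that the target has dimension at most $t\rk\Lambda<n\rk\Lambda$. So the kernel is not zero. It yields a vector $y$ with $0\leq v(y)<1/(2Q)$ and $v(\sum_ja_jy_j^Q)\geq1$. Dividing $y$ by a coordinate of least value proves the lemma.\quad$\Box$

\medskip
We finish by contracting variables, as Davenport and Lewis do over $\Q_p$ \cite{DL}. Consider a diagonal form $\sum_ja_jX_j^d$ over $E$ with nonzero coefficients. Define the \emph{gain} of a nonzero vector $x$ to be
$$v\Big(\sum_ja_jx_j^d\Big)-\min_jv(a_jx_j^d).$$
By i) and (b), $u_m(E)$ is at most some integer $U$ depending only on $d$, $i$ and $N$. Put $n_1=(U+1)^t$ and $n_0=d^Nn_1$.

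We claim that a form in $n_0$ variables has a vector of gain at least $1/2$. Some $n_1$ of its coefficients have values in the same class modulo $d$. Set the other variables equal to zero. After rescaling the form and the variables, we may assume that $a_1,\dots,a_{n_1}$ are units. The set
$$\mathcal{R}=\Big\{y\in\O^{n_1}\ :\ v\Big(\sum_ja_jy_j^Q\Big)\geq1/2\Big\}$$
is an $\O$-submodule, because $v(p)=1$. By Lemma \ref{frob}, its image in $\kappa_v^{n_1}$ meets every coordinate subspace of dimension $t+1$ nontrivially. This image therefore has codimension at most $t$. Lifting a basis of it, we find inside $\mathcal{R}$ a direct summand of $\O^{n_1}$ defined by at most $t$ linear equations. By (a), there is an $x\in E^{n_1}$ with $v(x)=0$ such that $(x_1^m,\dots,x_{n_1}^m)$ satisfies these equations. This $x$ has gain at least $1/2$.

It follows by induction that a form in $n_0^j$ variables has a vector of gain at least $j/2$. Indeed, split the variables into $n_0$ groups and choose in each a vector of gain at least $(j-1)/2$. If one of these vectors is a zero, we are done. Otherwise apply the claim to the diagonal form induced on their span; the gains add up.

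Take $j=4a+1$, so that the gain exceeds $2v(d)$. Let $a_1x_1^d$ be a term of least value, and let $\eta$ be the quotient of the whole sum by this term. Then $v(\eta)>2v(d)$, so $1-\eta$ has a $d$-th root in $E$ by Hensel's lemma. Multiplying $x_1$ by this root gives a nontrivial zero. Thus $u_d(E)<n_0^{4a+1}$, a bound which depends only on $d$, $i$ and $N$. Together with \eqref{rec}, this completes the proof of Theorem \ref{precise}.\quad$\Box$

\begin{thebibliography}{CDLR}
\bibitem[Ab]{Ab} S. Abhyankar, On the valuations centered in a local domain, \textit{Amer. J. Math.}, \textbf{78}, (1956), 321-348.
\bibitem[AK]{AK} G. I. Arkhipov, A. A. Karatsuba, Local representation of zero by a form, \textit{Izv. Akad. Nauk SSSR Ser. Mat.}, \textbf{45}, (1981), 948-961.
\bibitem[Be]{Be} V. G. Berkovich, \textit{Spectral theory and analytic geometry over non-Archimedean fields}, Math. Surveys Monogr., \textbf{33}, Amer. Math. Soc., (1990).
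\bibitem[Bi]{Bi} B. J. Birch, Homogeneous forms of odd degree in a large number of variables, \textit{Mathematika}, \textbf{4}, (1957), 102-105.
\bibitem[Br]{Br} R. Brauer, A note on systems of homogeneous algebraic equations, \textit{Bull. Amer. Math. Soc.}, \textbf{51}, (1945), 749-755.
\bibitem[CDLR]{CDLR} M. D. Choi, Z. D. Dai, T. Y. Lam, B. Reznick, The Pythagoras number of some affine algebras and local algebras, \textit{J. Reine Angew. Math.}, \textbf{336}, (1982), 45-82.
\bibitem[CTOP]{CTOP} J.-L. Colliot-Th\'el\`ene, M. Ojanguren, R. Parimala, Quadratic forms over fraction fields of two-dimensional Henselian rings and Brauer groups of related schemes, in \textit{Algebra, arithmetic and geometry (Mumbai, 2000)}, Tata Inst. Fund. Res., (2002), 185-217.
\bibitem[DL]{DL} H. Davenport, D. J. Lewis, Homogeneous additive equations, \textit{Proc. Roy. Soc. London Ser. A}, \textbf{274}, (1963), 443-460.
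\bibitem[Gr]{Gr} M. J. Greenberg, Rational points in Henselian discrete valuation rings, \textit{Publ. Math. IHES}, \textbf{31}, (1966), 59-64.
\bibitem[HHK]{HHK} D. Harbater, J. Hartmann, D. Krashen, Applications of patching to quadratic forms and central simple algebras, \textit{Invent. Math.}, \textbf{178}, (2009), 231-263.
\bibitem[Hu]{Hu} Y. Hu, The Pythagoras number and the $u$-invariant of Laurent series fields in several variables, \textit{J. Algebra}, \textbf{426}, (2015), 243-258.
\bibitem[Ja]{Ja} P. Jaworski, On the strong Hasse principle for fields of quotients of power series rings in two variables, \textit{Math. Z.}, \textbf{236}, (2001), 531-566.
\bibitem[Ku]{Ku} E. Kunz, On Noetherian rings of characteristic $p$, \textit{Amer. J. Math.}, \textbf{98}, (1976), 999-1013.
\bibitem[La1]{La1} S. Lang, On quasi algebraic closure, \textit{Ann. of Math.}, \textbf{55}, (1952), 373-390.
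\bibitem[La2]{La2} S. Lang, The theory of real places, \textit{Ann. of Math.}, \textbf{57}, (1953), 378-391.
\bibitem[Le]{Le} D. B. Leep, The $u$-invariant of $p$-adic function fields, \textit{J. Reine Angew. Math.}, \textbf{679}, (2013), 65-73.
\bibitem[Me]{Me} V. Mehmeti, Patching over Berkovich curves and quadratic forms, \textit{Compos. Math.}, \textbf{155}, (2019), 2399-2438.
\bibitem[Na]{Na} M. Nagata, Note on a paper of Lang concerning quasi algebraic closure, \textit{Mem. Coll. Sci. Univ. Kyoto Ser. A Math.}, \textbf{30}, (1957), 237-241.
\bibitem[Os]{Os} P. A. Ostrand, Dimension of metric spaces and Hilbert's problem 13, \textit{Bull. Amer. Math. Soc.}, \textbf{71}, (1965), 619-622.
\bibitem[PS]{PS} R. Parimala, V. Suresh, The $u$-invariant of the function fields of $p$-adic curves, \textit{Ann. of Math.}, \textbf{172}, (2010), 1391-1405.
\bibitem[Pu]{Pu} S. Pumpl\"un, Diagonal forms of higher degree over function fields of $p$-adic curves, arXiv:1705.08159, (2017).
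\end{thebibliography}
\end{document}
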